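\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\title{Symplectic 4-manifolds with local circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the symplectic cone of 4-manifolds that are glued from aspherical Seifert fibered pieces along incompressible flat 3-manifolds, with no condition on the gluing maps. This extends the theorems of Friedl--Vidussi and Bowden from global to local circle actions. As an application we decide which 4-dimensional mapping tori are symplectic and find their symplectic cones, answering a question of Hillman and of Li--Ni.
\end{abstract}
\maketitle

\section{Introduction}
Friedl and Vidussi \cite{FV1,FV2,FV3} found the symplectic cone of every 4-manifold with a free circle action. Building on work of Chen \cite{Ch}, Bowden \cite{Bo} extended their answer to fixed point free actions. We show that the same answer holds when the manifold is cut into pieces that carry unrelated circle actions, whose orbits need not even be coherently oriented. Such a manifold usually has no circle action on any finite cover.

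We begin with the definitions. Cohomology has real coefficients. A \emph{local circle action} on a compact connected oriented 4-manifold $W$ is a fixed point free circle action on a double cover $W'$, possibly the trivial one, whose generating vector field $V$ changes sign under the deck involution. A form on $W$ is \emph{invariant} if its lift is. If $\tau$ is an invariant representative of $\psi\in H^2(W)$, then $\iota_V\tau$ is a closed 1-form on the orbifold $W'/S^1$, and we write $p_*\psi$ for its class. A closed 1-form is \emph{non-degenerate} if neither it nor its restriction to the boundary has a zero. A class is \emph{fibered} if it has a non-degenerate representative. On an oriented 3-manifold these are the classes in the open cones over the fibered faces of the Thurston norm ball \cite{Th}.

A \emph{neck} is an orientable 4-manifold that is an interval bundle over a closed connected flat 3-manifold. A \emph{circle decomposition} of a closed connected oriented 4-manifold cuts it into finitely many necks and \emph{blocks}, with a neck on one side of each cut and a block on the other, so that each block carries a local circle action. If there is at least one neck, we require that each block be aspherical, with $\pi_1$-injective boundary and a fundamental group that is not virtually abelian. If there is no neck, nothing more is required.

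\begin{thm}\label{main}
Let $X$ be a 4-manifold with a circle decomposition and let $\psi\in H^2(X)$. The following conditions are equivalent:
\begin{enumerate}
\item $\psi$ is the class of a symplectic form,
\item $\psi$ is the class of a symplectic form that is invariant on every block,
\item $\psi^2>0$ and $p_*(\psi|_W)$ is fibered for every block $W$,
\item the pullback of $\psi$ to some finite cover is the class of a symplectic form.
\end{enumerate}
\end{thm}

The case of no necks and trivial double cover is (\cite{Bo}, Theorem 1). The additional generality is what is needed for the question of which 4-dimensional mapping tori are symplectic, raised in (\cite{Hi}, \S13.6) and (\cite{LN}, \S1). Baykur--Friedl \cite{BF} and Li--Ni \cite{LN} constructed symplectic forms on finite covers of many mapping tori. We obtain a complete answer for the mapping tori themselves.

\begin{thm}\label{tori}
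Let $X$ be the mapping torus of an orientation preserving diffeomorphism $f$ of a closed connected oriented 3-manifold $Y$, and let $\psi\in H^2(X)$.
\begin{enumerate}
\item[(a)] If $b_1(Y)=0$, or if $Y$ is reducible and not $S^2\times S^1$, then $X$ is not symplectic.
\item[(b)] If $Y$ is $S^2\times S^1$ or is finitely covered by a torus bundle, then $\psi$ is symplectic if and only if $\psi^2>0$.
\item[(c)] In all other cases $X$ has a circle decomposition whose blocks are the mapping tori of the first return maps of $f$ on the geometric pieces of $Y$. The class $\psi$ is symplectic if and only if $\psi^2>0$ and $p_*\psi$ is fibered on every block.
\end{enumerate}
\end{thm}

Parts (a) and (b) collect known results, and (c) is new. On a hyperbolic piece the return map can be taken periodic and the circles are the orbits of its suspension. On a Seifert piece they are the Seifert fibers.

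To obstruct symplectic forms we combine Seiberg--Witten gluing in finite covers with the vanishing theorem of \cite{FV3}. Ni \cite{Ni1} used this strategy for knot surgery in torus bundles, and that is the closest earlier result beyond circle actions that we know of. Here there are three further difficulties. Covers must be built across blocks with non-trivial Euler class, $\psi$ might vanish on a neck, and every class satisfying (3) must be realised on $X$ itself.

\section{Proof of Theorem \ref{main}}
We need four lemmas. The first extends (\cite{Bo}, Lemma 1) by allowing boundary, signs and orientation reversing maps. The rational case follows Edmonds and Livingston \cite{EL}, and the irrational case is an equivariant form of an argument of Thurston \cite{Th}.

\begin{lem}\label{equiv}
Let a finite group $G$ act smoothly on a compact connected orientable 3-manifold $M$, and let $\epsilon\colon G\to\{\pm1\}$ be a character. A fibered class $\phi$ with $g^*\phi=\epsilon(g)\phi$ for all $g$ has a non-degenerate representative $\alpha$ with $g^*\alpha=\epsilon(g)\alpha$.
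\end{lem}
\begin{proof}
Call such classes and forms equivariant. We may assume that $M$ is closed. Otherwise let $G\times\Z_2$ act on the double, with $\epsilon=1$ on the reflection. A reflection invariant form kills the normal direction along $\partial M$, so if it has no zeros then neither does its restriction to $\partial M$. If $M=S^2\times S^1$, there is an invariant metric modelled on $S^2\times\R$ by \cite{DL}, and the harmonic representative is parallel and equivariant. So assume that $M$ is irreducible, with fibers of positive genus.

Suppose first that $\phi$ is primitive and integral. Fix any invariant metric and let $\Sigma$ be a least area surface homotopic to a fiber. A fiber is non-zero in mod 2 homology, so $\Sigma$ does not double cover a one-sided surface. Hence $\Sigma$ is embedded, and its translates are pairwise disjoint or equal (\cite{FHS}, Theorems 5.1 and 6.2). They are fibers and cut $M$ into products $\Sigma\times I$ \cite{Wa}. The stabiliser of each of these preserves some product structure (\cite{MS}, Theorem 8.1). The differentials of the interval coordinates, cooriented by $\phi$ and smoothed equivariantly along $G\Sigma$, give an equivariant non-degenerate representative of a positive multiple of $\phi$.

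In general, choose a small open convex cone $C$ of fibered classes around $\phi$. The equivariant classes form a rational subspace, so $\phi$ is a positive combination of primitive integral equivariant classes in $C$. By induction it suffices to prove the following. If $\alpha$ is equivariant and non-degenerate with $[\alpha]\in C$, and $\phi_1\in C$ is primitive, integral and equivariant, then $[\alpha]+u\phi_1$ has an equivariant non-degenerate representative for all $u\ge0$.

There is a closed 2-form $\Omega$ with $\alpha\wedge\Omega>0$ \cite{Ca}. Averaging with signs, we may assume that $G$ preserves $\Omega$ up to sign. Choose an invariant metric in which $\ker\Omega\perp\ker\alpha$ and $\Omega$ is the area form on $\ker\alpha$. The leaves of $\alpha$ are calibrated by $\Omega$, hence minimal. Let $\Sigma$ be a least area fiber of $\phi_1$ in this metric. If $\Sigma$ is a leaf, then $[\alpha]$ is a positive multiple of $\phi_1$ and there is nothing to prove. Otherwise each zero of $\alpha|_\Sigma$ is a tangency of two distinct minimal surfaces, so it is isolated and has negative index. Let $I_+$ and $I_-$ be the sums of the indices at the points where the coorientations agree and disagree. Then
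\[I_++I_-=\chi(\Sigma),\qquad I_+-I_-=\langle e(\ker\alpha),[\Sigma]\rangle .\]
If $\Sigma$ is a torus, there are no tangencies. If not, the right hand sides are equal, because $[\alpha]$ and $\phi_1$ lie over the same fibered face (\cite{Th}, Theorem 3). In both cases $I_-=0$, so $\alpha$ is nowhere a negative multiple of the conormal of $G\Sigma$. Let $\theta=\rho(s)\,ds$, with $\rho\geq0$, be an equivariant Thom form in a thin tubular neighbourhood of $G\Sigma$. Then $[\theta]$ is a positive multiple of $\phi_1$, and $\alpha+u\theta$ has no zeros for $u\ge0$.
\end{proof}

The second lemma extends covers of the blocks to covers of $X$. Its 3-dimensional model is due to Wilton and Zalesskii \cite{WZ}. In our setting the fiber of one block is generally a base direction in the next, so the fibers must be unwrapped by exactly prescribed amounts.

\begin{lem}\label{covers}
Suppose that $X$ has a neck, and for each block $W$ let $H_W\subset\pi_1W$ be a subgroup of finite index. Then $X$ has a finite regular cover in which every neck is $T^3\times I$ and every block $P$ over $W$ has the following properties: $\pi_1P\subset H_W$, $b_2^+(P)\ge2$, and $P$ is a principal circle bundle over a 3-manifold with at least three boundary tori.
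\end{lem}
\begin{proof}
\emph{Step 1: a single block.} The orbits in $W'$ have infinite order in $\pi_1$, since this holds in the closed aspherical boundary components \cite{CR}. The lifted $\R$-action on the universal cover is therefore free, and its quotient is a contractible manifold covering the orbifold $W'/S^1$. By \cite{BLP} this orbifold has a finite manifold cover $M$. Pulling back gives a finite cover $P$ of $W$ that is a principal bundle $p\colon P\to M$, with Euler class $e$ say.

The manifold $M$ is aspherical, has incompressible toroidal boundary and is not covered by $T^2\times I$. Such a manifold has finite covers with non-peripheral homology of arbitrarily large rank (\cite{CLR}, see also \cite{AFW}, Chapter 3). So we may assume that the image of $H^1(M,\partial M)$ in $H^1(M)$ has dimension at least three. Taking a cyclic cover associated to a class in this image, we also get at least three boundary tori. There is a plane of classes $a\in H^1(M,\partial M)$ with $a\cup e=0$ that injects into $H^1(M)$. By the Gysin sequence it lifts to $H^2(P,\partial P)$, where it pairs non-degenerately with a plane in the isotropic subspace $p^*H^2(M,\partial M)$. Thus $b_2^+(P)\ge2$.

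All these properties pass to finite covers. We may therefore assume that $H_W$ is normal and equal to $\pi_1P$.

\emph{Step 2: refining the decomposition.} Choose the JSJ decomposition of $M$ invariant under the deck group of $P\to W$ (\cite{MS}, \S8). Thicken the tori invariantly, absorbing any twisted interval bundles over the Klein bottle. The corresponding parts of the blocks, together with the necks, will be called \emph{thin} pieces, and the remaining parts \emph{thick} pieces. This gives a graph of groups decomposition of the torsion free group $\pi_1X$.

By Mostow rigidity or Nielsen realisation, the group $\Gamma$ of a thick piece is an extension
\[1\to K\to\Gamma\to Q\to1,\]
where either $Q$ is a non-uniform lattice in $\mathrm{Isom}(\mathbb H^3)$ and $K\cong\Z$, or $Q$ is a non-uniform lattice in $\mathrm{Isom}(\mathbb H^2)$ and $K$ is virtually $\Z^2$. The boundary groups are the preimages of the cusp groups. Let $A\cong\Z$ or $\Z^2$ be the Fitting subgroup of $K$, that is, its largest nilpotent normal subgroup.

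The group $N$ of a thin piece contains its boundary group $N'$ with index at most two, and is virtually a central extension of $\Z^2$ by $\Z$. The Fitting subgroup $F$ of $N'$ has finite index and nilpotency class at most two. The two sides of the universal cover of the piece give subgroups $A_i\subset K_i\subset N'$, $i=1,2$, and $N$ preserves the set $\{A_1,A_2\}$. By maximality of Fitting subgroups, $F\cap K_i=A_i$. The group $F/A_i$ is nilpotent and of finite index in the crystallographic group $N'/K_i$, so it consists of translations. In particular it is free abelian, and $[F,F]\subset A_i$.

\emph{Step 3: thin pieces.} Write $B^n$ for the subgroup generated by the $n$-th powers in a group $B$. Using one sufficiently divisible $n$ for all pieces, put
\[L=A_1^n\,A_2^n\,F^{2n}\subset F^n .\]
This is a normal subgroup of finite index in $N$. We claim that
\begin{equation}\label{level}
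L\cap K_i=A_i^n.
\end{equation}
Work modulo $[F,F]^n$, which lies in $A_1^n$. Then $n$-th powers are central in $F$, and $g\mapsto g^{2n}$ is a homomorphism. So each element of $L$ has the form $a_1^na_2^ng^{2n}$ with $a_i\in A_i$ and $g\in F$. If it lies in $K_1$, then it lies in $A_1$, and $a=a_2g^2\in A_1$ because $F/A_1$ is free abelian. Since
\[a^n=a_2^n\,g^{2n}\,[g,a_2]^{n(n-1)},\]
our element is congruent to $a_1^na^n\in A_1^n$. This proves \eqref{level} for $i=1$, and the other case is symmetric.

\emph{Step 4: thick pieces.} Let $N_j\subset\Gamma$ be the boundary groups and $L_j\subset N_j$ the subgroups just defined. Denote their images in $Q$ by $\overline N_j$ and $\overline L_j$. Let $\Lambda\subset\Gamma$ be the normal closure of the $L_j$ and $\overline\Lambda\subset Q$ its image. The group $Q$ is virtually compact special \cite{Wi} and hyperbolic relative to the $\overline N_j$. For sufficiently divisible $n$, the Dehn filling theorems give:
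\begin{itemize}
\item $\overline\Lambda\cap\overline N_j=\overline L_j$ (\cite{Os}, Theorem 1.1);
\item $\overline\Lambda$ is the free product of the groups $t\overline L_jt^{-1}$, where for each $j$ the element $t$ runs over a suitable left transversal of $\overline N_j\overline\Lambda$ (\cite{Sun}, Theorem 5.1);
\item $Q/\overline\Lambda$ is hyperbolic and virtually special (\cite{Wi}, Theorem 15.6, or \cite{Ei}, Theorem 2), hence residually finite and good in the sense of Serre \cite{MZ}.
\end{itemize}
By \eqref{level}, $L_j/A^n$ maps isomorphically to $\overline L_j$. Lift each $t$ to $\tilde t\in\Gamma/A^n$, and let $\Lambda'$ be generated by the groups $\tilde t(L_j/A^n)\tilde t^{-1}$. By the free product property, $\Lambda'$ maps isomorphically to $\overline\Lambda$. Every element of $\Gamma/A^n$ lies in some $\Lambda'\,\tilde t\,(N_j/A^n)$, because $K\subset N_j$. So $\Lambda'$ contains every conjugate of $L_j/A^n$, and $\Lambda'=\Lambda/A^n$. It follows that $\Lambda\cap K=A^n$, and then that $\Lambda\cap N_j=L_j$.

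The group $\Gamma/\Lambda$ maps with finite kernel onto a good residually finite group, so it is residually finite. Choose a finite quotient into which the finite groups $N_j/L_j$ inject. Its kernel $L_\Gamma\subset\Gamma$ satisfies $L_\Gamma\cap N_j=L_j$. For divisible $n$ we have $\Lambda\subset H_W$, so we may also take $L_\Gamma\subset H_W$. Likewise $L\subset H_W$ for the thin pieces inside $W$.

\emph{Step 5: assembly.} The quotients $\Gamma/L_\Gamma$ and $N/L$ form a graph of finite groups with edge groups $N'/L$. Its fundamental group $\Phi$ is a virtually free quotient of $\pi_1X$. The image $\Phi_W$ of $\pi_1W$ is the group of a subgraph, and the kernel of $\pi_1W\to\Phi_W$ lies in $H_W$. Finitely generated subgroups of $\Phi$ are separable by M.~Hall's theorem. Hence $\Phi$ has a torsion free normal subgroup of finite index that meets each $\Phi_W$ inside the image of $H_W$. Its preimage in $\pi_1X$ meets $\pi_1W$ inside $H_W$, and it meets each neck group in $L\cong\Z^3$. This is the required cover.
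\end{proof}

We next recall what we need from Seiberg--Witten theory. For a closed oriented 4-manifold $Z$ with $b_2^+\ge2$ and $\psi\in H^2(Z)$ set
\[S(Z,\psi)=\sum_{\mathfrak s}SW_Z(\mathfrak s)\,t^{c_1(\mathfrak s)\cdot\psi}.\]
For an integral degree one class $\phi$, let $\Q(t)_\phi$ be the local system on which a loop $\gamma$ acts by $t^{\phi(\gamma)}$.
\begin{enumerate}
\item[(A)] If $\psi$ is symplectic, then $S(Z,\psi)\ne0$. Indeed, the canonical spin$^c$ structure has invariant $\pm1$ and is the only one with non-zero invariant that attains its value of $c_1\cdot\psi$ \cite{Ta1}.

\item[(B)] Let $\psi$ be integral, and cut $Z$ along disjoint 3-tori, on each of which $\psi\neq0$, into pieces $Z_i$ with $b_2^+>0$. Then
\[S(Z,\psi)=\pm\prod_i S(Z_i,\psi|_{Z_i}).\]
Each factor is a formal Laurent series that depends, up to sign, only on the oriented manifold $Z_i$ and on $\psi|_{Z_i}$. This is (\cite{Ta2}, Theorem 1.1), with the relative Chern classes paired with $\psi$.

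\item[(C)] Let $p\colon Z\to B$ be a principal circle bundle and $\psi$ an integral class with $\phi=p_*\psi\ne0$. If $H_1(B;\Q(t)_\phi)\ne0$, then $S(Z,\psi)=0$. For by (\cite{Ba}, Theorem C) and \cite{MT}, the Alexander polynomial $\Delta_{B,\phi}(t^2)$ equals $(t^{2d}-1)^2S(Z,\psi)$ up to a unit, where $d$ is the divisibility of $\phi$ (cf.\ \cite{FV3}, \S6).

\item[(D)] Let $Z=Z_1\cup_YZ_2$, where $b_2^+(Z_i)\ge2$ and $Y$ is $T^3$ or $T^3\#T^3$. If $\psi|_Y=0$, then $S(Z,\psi)=0$. For the dual of $\psi$ is represented by a cycle missing $Y$, so the pairing formula computes $S(Z,\psi)$ through the untwisted Floer groups of $Y$ with real coefficients. The relative invariant of $Z_1$ lies in the reduced group (\cite{KM}, \S\S3.5--3.11). That group vanishes for $T^3$ \cite{OS1}, and hence for $T^3\#T^3$ by the K\"unneth formula \cite{OS2}, where we use \cite{KLT} to pass between the two Floer theories.
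\end{enumerate}

\begin{lem}\label{obstruction}
Let $\overline X$ be a cover as in Lemma \ref{covers} and let $\psi\in H^2(\overline X)$ be symplectic. Then $\psi$ is non-zero on every neck, and $p_*\psi$ is fibered on every block.
\end{lem}
\begin{proof}
Suppose that $\psi$ vanishes on a neck. If the neck separates, each side contains a block, and (A) contradicts (D). If not, pass to the double cover dual to the neck. It is cut into two halves by two 3-tori. Join these by an arc in one half, and transfer a neighbourhood of the arc to the other half. The common boundary becomes $T^3\#T^3$, and again (A) contradicts (D).

Now suppose that $\phi=p_*\psi$ is not fibered on a block $P\to M$. The non-fibered classes form a finite union of rational polyhedral cones \cite{Th}, the map $p_*$ is rational, and the symplectic cone is open. So we may assume that $\psi$ is integral. If $\phi\ne0$, then by (\cite{FV3}, Theorem 1.1) some finite cover of $M$ has non-zero first homology with coefficients in $\Q(t)_\phi$. By transfer, so do all its finite covers. Applying Lemma \ref{covers} to $\overline X$, we may therefore assume that
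\begin{equation}\label{alt}
\phi=0\qquad\text{or}\qquad H_1(M;\Q(t)_\phi)\ne0 .
\end{equation}

Identify each component of $\partial P$ with $\R^3/\Z^3$ so that $V$ is constant. Glue two copies of $P$ by $-\mathrm{id}$ on each component, and call the result $Z$. The map $-\mathrm{id}$ reverses the orientation of $T^3$, acts trivially on $H^2(T^3)$ and sends $V$ to $-V$. Thus both halves of $Z$ carry the orientation of $P$, and there is an integral class $\psi_Z$ that restricts to $\psi|_P$ on both. Moreover $V$ and $-V$ combine to a free action on $Z$, with base $B=M\cup M$. The class $\phi_B=p_*\psi_Z$ restricts to $\phi$ and $-\phi$. We may assume $\phi_B\neq0$: adding to $\psi_Z$ a Mayer--Vietoris coboundary from $H^1(\partial P)$ lets us add to $\phi_B$ the dual of a component of $\partial M$, and these tori do not separate $B$.

We claim that $H_1(B;\Q(t)_{\phi_B})\ne0$. Use the Mayer--Vietoris sequence with these coefficients. If $\phi$ is non-zero on every boundary torus, then $H_*(\partial M)=0$ and the claim follows from \eqref{alt}. Otherwise the map
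\[H_0(\partial M)\to H_0(M)\oplus H_0(M)\]
has a kernel. Indeed, for $\phi\ne0$ its source is non-zero and its target is zero, and for $\phi=0$ they have dimensions at least three and exactly two. This proves the claim.

By (B) and (C) we get $S(P,\psi|_P)^2=\pm S(Z,\psi_Z)=0$. Hence $S(P,\psi|_P)=0$, and (B) gives $S(\overline X,\psi)=0$. This contradicts (A).
\end{proof}

The last lemma is a relative version of the existence theorem in \cite{FV2}. We prove it by Sullivan's Hahn--Banach method \cite{Su}.

\begin{lem}\label{positive}
Let $p\colon P\to M$ be a principal circle bundle over a compact connected oriented 3-manifold. Let $\tau$ be a closed invariant 2-form such that $\alpha=\iota_V\tau$ is non-degenerate. Suppose that each component of $\partial P$ is a flat 3-torus on which $V$ and the restriction of $\tau$ have constant coefficients. If $\tau^2>0$ along $\partial P$ and $\int_P\tau^2>0$, then $(\tau+p^*d\gamma)^2>0$ for some 1-form $\gamma$ supported in the interior of $M$.
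\end{lem}
\begin{proof}
We omit $p^*$ from the notation. Let $\eta$ be a connection form with constant coefficients on $\partial P$. Then $\tau^2=2\eta\wedge\alpha\wedge\tau=\eta\wedge\mu$ for a 3-form $\mu$ on $M$, and
\[(\tau+d\gamma)^2=\eta\wedge(\mu+2\alpha\wedge d\gamma).\]
If no $\gamma$ works, the Hahn--Banach theorem gives a non-zero non-negative functional $u$ on continuous 3-forms with $u(\mu)\le0$ and $u(\alpha\wedge d\gamma)=0$ for all $\gamma$. Since $\mu>0$ along $\partial M$, these properties survive if we discard the part of the measure $u$ carried by $\partial M$. As a generalised function on the interior, $u$ satisfies $\alpha\wedge du=0$.

Flowing along a vector field tangent to $\partial M$ on which $\alpha=1$, we identify the universal cover with the product of a connected leaf and $\R$, so that $\alpha$ is the differential of the second coordinate. Thus $u$ comes from a measure on $\R$ that is invariant under the periods of $\alpha$. If the periods are dense, then $u$ is a positive constant, contradicting $\int\mu>0$.

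Otherwise $\alpha=dh$ for a fibration $h\colon M\to\R/c\Z$, and $u$ is pulled back from this circle. For any smooth function $E$ on the circle, the identities $d\eta\wedge\tau=\eta\wedge d\eta\wedge dh$ and $d\eta\wedge d\eta=0$ give
\[d\big(E'(h)\,\eta\wedge\tau+E(h)\,\eta\wedge d\eta\big)=-\tfrac12E''(h)\,\tau^2 .\]
On each boundary torus $d\eta=0$, the form $\eta\wedge\tau$ is constant, and $h$ is affine and non-constant. So the boundary term in Stokes' theorem vanishes, and $\int E''(h)\mu=0$ for all $E$. As in the Duistermaat--Heckman theorem, it follows that $h_*\mu$ has constant density. The constant is positive, so $u(\mu)>0$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly $(2)\Longrightarrow(1)\Longrightarrow(4)$.

$(4)\Longrightarrow(3)$: Certainly $\psi^2>0$. Choose a finite regular cover $\overline X$, with deck group $G$, on which $\psi$ lifts to a symplectic class $\overline\psi$ and whose blocks are principal bundles $P\to M$. If there is a neck, we take it as in Lemma \ref{covers}. If there is none, it exists because the base of a fixed point free action on a symplectic 4-manifold has a finite manifold cover (\cite{Ch}, Proposition 1.8). Each class $p_*\overline\psi\in H^1(M)$ is fibered, by Lemma \ref{obstruction} in the first case and by (\cite{FV3}, Theorem 1.3) in the second.

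The stabiliser of $P$ acts on $M$, and $g_*V=\epsilon(g)V$ defines a character for which $p_*\overline\psi$ is equivariant. Lemma \ref{equiv} gives an equivariant non-degenerate representative. It descends to $W'/S^1$, where it represents a positive multiple of $p_*\psi$.

$(3)\Longrightarrow(2)$: Again take a finite regular cover $\overline X$ whose blocks are principal bundles and whose necks are $T^3\times I$. If there is no neck, it exists because $\psi$ lifts to a symplectic class on the double cover $X'$ by (\cite{Bo}, Theorem 1). By Lemma \ref{equiv} we can represent $p_*\overline\psi$ on each block by a non-degenerate form $\alpha$, in such a way that the collection of tensors $V\otimes\alpha$ is $G$-invariant.

We first put the necks into a normal form. Let $R\to T$ be a boundary component of $P\to M$, and let $H\subset G$ be its stabiliser. Choose a closed 1-form $\beta$ on the torus $T$ with $\alpha\wedge\beta>0$ \cite{Ca}. As $H$ preserves the orientation of $R$, it acts on that of $T$ by $\epsilon$. So we can average and assume that $\beta$ is $H$-invariant. Averaging also gives a flat connection form $\eta$ on $R$ with $g^*\eta=\epsilon(g)\eta$ for $g\in H$. The closed coframe $(\eta,\alpha,\beta)$ defines a flat metric on the boundary component $R/H\subset X$.

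The adjacent neck induces a second flat metric on $R/H$. Since $\alpha|_T$ is not exact, $\psi$ is non-zero on $R/H$, which is therefore Haken. By Bieberbach's theorem the two affine structures differ by a diffeomorphism homotopic to the identity, and by \cite{Wa} it is isotopic to the identity. Reparametrising the neck, we may assume that they agree. Now attach equivariant collars inside the blocks, chosen along $\ker\alpha$ and invariant under the circle actions. Each neck of $\overline X$ then becomes
\[T^3\times[-1,1]\subset T^3\times[-2,2],\]
where $G$ acts by affine maps of $T^3$ and by $s\mapsto\pm s$ on the interval. On each of the two collars the respective $V,\alpha,\beta,\eta$ have constant coefficients.

Choose a closed representative $\tau$ of $\overline\psi$ that on each $T^3\times[-2,2]$ is the pullback of a constant form $\sigma$ on $T^3$. Average it over the circle action on each block. Then $\iota_V\tau=\alpha-dk$ for a function $k$ on $M$. This function is constant on each collar, because cohomologous constant forms are equal. Extend $\eta$ to a connection form on $P$, and extend $k\eta$ into the necks by a cutoff in $s$. Subtracting $d(k\eta)$ for every block, we arrange that
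\begin{equation}\label{form}
\begin{aligned}
&\tau\text{ is invariant and }\iota_V\tau=\alpha&&\text{on the blocks},\\
&\tau=\sigma+ds\wedge\lambda(s)&&\text{on the necks}.
\end{aligned}
\end{equation}
Here $\lambda(s)$ is a path of constant 1-forms on $T^3$, and the second formula also holds on the collars.

We may replace $\lambda$ by any path supported in $(-2,2)$ that has the same integral and satisfies $\lambda(V)=0$ on the collars. This changes $\tau$ by an exact form and preserves \eqref{form}. Now
\[\tau^2=2\,ds\wedge\lambda\wedge\sigma=\ell(\lambda)\,\mathrm{vol}\]
for a linear function $\ell$. On each collar $\ell(\beta)\ne0$, since $\iota_V(\beta\wedge\sigma)=\alpha\wedge\beta$. Take $\lambda(s)$ to be a multiple of $\beta$ on each collar. Then we can make $\tau^2$ positive on the closed neck with arbitrarily small integral there, and split the remaining integral between the two collars in any way we like. The resulting error in $\int\lambda\,ds$ lies in $\ker\ell$, and it can be corrected inside the neck without changing $\tau^2$.

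We can thus move any amount of signed volume between adjacent blocks. As $\overline X$ is connected and $\overline\psi{}^2>0$, we can arrange that $\int_P\tau^2>0$ for every block. Lemma \ref{positive} now gives a symplectic form $\omega$ in the class $\overline\psi$ that satisfies \eqref{form}.

For $g\in G$ the form $g^*\omega$ satisfies \eqref{form} with the same $\alpha$ and $\sigma$, since $\sigma$ is determined by $\overline\psi$. Among forms satisfying \eqref{form}, positivity of the square is a convex condition: the square is $2\eta\wedge\alpha\wedge\omega$ on a block and $\ell(\lambda)\,\mathrm{vol}$ on a neck. So the average of $\omega$ over $G$ is symplectic, and it descends to the form required in (2).
\end{proof}

\begin{rem}
Some conditions on the blocks are necessary. If $M$ is fibered and we cut $S^1\times M$ along $S^1\times T$, where $T$ is a torus in a ball, then (3) fails for every symplectic class. It also fails for a block $T^3\times I\subset T^4$ whose orbits span the kernel of $\psi|_{T^3}$. We do not treat necks modelled on Nil, or blocks that are torus bundles with arbitrary monodromy.
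\end{rem}

\section{Proof of Theorem \ref{tori}}
\begin{proof}[Proof of Theorem \ref{tori}]
(a) If $b_1(Y)=0$, then $H^2(X)=0$ by the Wang sequence. If $Y$ is reducible and is neither $S^2\times S^1$ nor $\R P^3\#\R P^3$, then Ni \cite{Ni2} showed that no finite cover of $X$ is symplectic.

(b) If $\psi^2>0$, then $b_1(X)\ge2$, because $\chi(X)=0$. By (\cite{LN}, Lemma 3.2 and Proposition 3.5), $X$ is then an orientable $S^2$- or $T^2$-bundle over $T^2$. On these manifolds every class of positive square is symplectic \cite{LL,Ge}.

(c) Here $Y$ is Haken. It contains a possibly empty family of incompressible tori and Klein bottles, canonical up to isotopy, such that each complementary piece is hyperbolic or is Seifert fibered over an orbifold of negative Euler characteristic. Isotope $f$ to preserve a regular neighbourhood $\nu$ of this family. By Mostow rigidity, the uniqueness of the Seifert fibrations and \cite{Wa}, a further isotopy makes the first return map periodic on each hyperbolic piece and fiber preserving on each Seifert piece (cf.\ \cite{LN}, \S2).

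In the first case the suspension flow is a fixed point free circle action. In the second the Seifert fibers give a Seifert fibration of the mapping torus. On the double cover that orients the fibers, parametrising them proportionally to arc length gives a local circle action. These mapping tori are aspherical, their boundaries are $\pi_1$-injective, and their groups are not virtually abelian.

The mapping torus of $f|_\nu$ is a union of interval bundles over torus or Klein bottle bundles over $S^1$. These 3-manifolds are flat provided that their monodromies have finite order up to isotopy. For a Klein bottle this is automatic, and for a torus next to a hyperbolic piece it follows from periodicity. On a torus between Seifert pieces, a power of $f$ fixes the two fiber classes, which are linearly independent. So we have a circle decomposition, and Theorem \ref{main} applies.
\end{proof}

\begin{rem}
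The fibered classes in (c) need not fit together to a fibration of $Y$. Let $\Sigma$ be a torus with two discs removed. Form $Y$ from two copies $Y_1,Y_2$ of $\Sigma\times S^1$, interchanging the oriented boundary circle and the fiber on both tori. Both fibers are rationally null-homologous, so $Y$ does not fiber.

Let $u_i\in H^1(Y_i)$ be the class of the projection to $S^1$, and let $\Omega\in H^2(Y)$ be dual to a loop crossing each torus once. The mapping torus of Dehn twists along the two tori is glued from $Y_1\times S^1$ and $Y_2\times S^1$ by shears. The classes $\Omega+u_i\wedge dt$ match across a torus with twist vector $w$ exactly when $u_1-u_2=\pm\iota_w\Omega$ there. This equation has an integral solution $w$ on each torus. The resulting class $\psi$ is non-zero on the necks, so adding a Mayer--Vietoris coboundary makes $\psi^2>0$. By Theorem \ref{tori} this mapping torus is symplectic.
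\end{rem}

\end{document}
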